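# Domination of 3-manifolds is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In his 2002 ICM address, Shicheng Wang asked whether one can decide if a closed 3-manifold admits a map of a given degree, in particular degree one, onto another. We prove that no such algorithm exists, even when the source is hyperbolic and the target is a fixed Nil manifold. The existence of a map of nonzero degree is also undecidable, and the set of mapping degrees between two fixed 3-manifolds can be non-recursive. In the other direction, we give an algorithm for every prime target that is neither Nil nor Sol. For this we solve the equation problem in the fundamental groups of all closed orientable 3-manifolds without Nil or Sol summands.

## 1. Introduction

Manifolds named $M$ or $N$ are closed, connected, oriented and 3-dimensional. Algorithms receive and return them as triangulations. Let $D(M,N)$ be the set of degrees of maps $M\to N$. We say that $M$ *dominates* $N$ if $D(M,N)\ne\{0\}$, and *$d$-dominates* $N$ if $D(M,N)$ contains $d$ or $-d$.

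Wang and Zhou [WZ] proved that any $M$ 1-dominates only finitely many geometric manifolds. In [W], Wang presents this finiteness problem as one of two "testing cases" for the following question, which he calls fundamental.

> **Question** [W, Question 1.1]. Given a pair of closed 3-manifolds $M$ and $N$, can one decide if $M$ $d$-dominates $N$? In particular, can one decide if $M$ 1-dominates $N$?

**Previous results.** Both testing cases are settled. Liu [Liu] proved that $M$ $d$-dominates only finitely many manifolds for each $d\ge1$. Derbez, Sun and Wang [DSW] determined the targets for which $D(M,N)$ is always finite.

For the Question itself, the known answers are positive and concern special cases. They include degree-one maps between Seifert manifolds with infinite fundamental group [Ro], maps to lens spaces [HWZ], and maps to the Poincaré sphere [HMZ]. Löh and Uschold [LU] observed that $D(M,N)$ is always recursively enumerable. Finite sets containing $0$ and additive monoids have been realized as degree sets, in suitable dimensions [CMV, CMVV].

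**New results.** The answer to the Question is no.

**Theorem A.** *Let $N$ be any Nil manifold, for example the circle bundle of Euler number one over the torus.*

1. *For each $d\ge1$, no algorithm decides whether a given hyperbolic $M$ $d$-dominates $N$.*
2. *There is an integral homology sphere $W$ such that no algorithm decides whether a given $M$ dominates $N\# W$.*

This contrasts with the homeomorphism problem, which is decidable [Ku]. We can also prescribe entire degree sets.

**Theorem B.** *For every Nil manifold $N$ there is an integer $c>0$ with the following property. Given integral quadratic forms $Q_1,\dots,Q_r$ and an integral quartic form $P$ in $\xi=(\xi_0,\dots,\xi_n)$, one can construct a hyperbolic $M$ with*
$$D(M,N)=\{c\,t^2P(\xi)\ :\ t\in\mathbb Z,\ \xi\in\mathbb Z^{n+1},\ Q_1(\xi)=\dots=Q_r(\xi)=0\}.$$
*In particular, $D(M,N)$ is non-recursive for some hyperbolic $M$, and Hilbert's tenth problem over $\mathbb Q$ reduces to deciding domination of $N$.*

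Among prime targets, this behaviour is exceptional.

**Theorem C.** *Fix a prime $N$ that is not Nil. There is an algorithm that decides whether a given $M$ dominates $N$. If $N$ is also not Sol, there is an algorithm that decides, given $M$ and $d$, whether $d\in D(M,N)$.*

Thus **for a prime, non-Sol target $N$, the 1-domination problem is decidable if and only if $N$ is not Nil.** A negative solution of Hilbert's tenth problem over $\mathbb Q$ was announced in [OAI]. Granting it, Theorems B and C show that domination of an arbitrary prime $N$ is decidable if and only if $N$ is not Nil. None of our theorems depends on [OAI].

Theorem C rests on a group-theoretic result.

**Theorem D.** *Suppose that $N$ has no Nil or Sol prime summand. Then one can decide whether a finite system of equations with constants has a solution in $\pi_1N$. This remains true if the images of the unknowns in a finite quotient are prescribed.*

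The equation problem for 3-manifold groups was posed in [AFW1, Question 5.2]. Gray and Levine [GL] showed that it is undecidable for Nil manifolds, and proposed classifying the decidable cases. Decidability was known for hyperbolic groups [RS, DG], for their central extensions [Lia], and for torsion-free groups hyperbolic relative to virtually abelian subgroups [Da]. Theorem D includes all closed irreducible non-geometric manifolds. It also proves the closed orientable case of the conjecture in [GL] on Seifert manifolds with hyperbolic base.

We leave open the prescribed-degree problem for Sol targets and the classification of non-prime targets. The algorithms in Theorems C and D use finitely many constants that depend on $N$, and we do not claim uniformity in $N$.

Throughout, $\Gamma=\pi_1M$. If $N$ is aspherical, each homomorphism $\varphi:\Gamma\to\pi_1N$ is induced by a map that is unique up to homotopy, and $\deg\varphi$ denotes its degree. We use geometrization freely.

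## 2. Undecidability

### Nil manifolds

In Sections 2 and 3, $N$ is Nil and $G=\pi_1N$. We recall its structure from [Sc].

The group $G$ acts on the Euclidean plane as a crystallographic group without reflections. The kernel of the action is infinite cyclic, generated by an element $z$. The group $F$ of linear parts is cyclic of order $1,2,3,4$ or $6$, or is $(\mathbb Z/2)^2$. In particular, $F$ is abelian of exponent dividing 12.

Let $\Lambda=\ker(G\to F)$. The corresponding cover $\hat N$ is a principal circle bundle over $T^2$ with Euler number $\pm e$, where $e\ge1$. Write $\bar g\in\mathbb Z^2$ for the translation defined by $g\in\Lambda$. The element $z$ is central in $\Lambda$, and
$$[g,h]=z^{\langle g,h\rangle},\qquad \langle g,h\rangle=e\det(\bar g,\bar h)\qquad(g,h\in\Lambda).$$

Let $\gamma$ be the standard connection form on $\hat N$, with fibres of length one. Deck transformations preserve it up to sign. Orient $N$ by $\gamma\wedge d\gamma$; this loses no generality, since we may reverse the orientation of $M$. Then
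$$\deg f=\kappa\int_M f^*(\gamma\wedge d\gamma),\qquad \kappa=|F|/e. \tag{1}$$

Fix $x_0,y_0\in\Lambda$ with $\langle x_0,y_0\rangle>0$. Put $x=x_0^{12}$, $y=y_0^{12}$ and $m=\langle x,y\rangle$. For every endomorphism $\varphi$ of $G$,
$$\deg\varphi=\delta^2,\qquad\text{where }\ \delta=\langle\varphi x,\varphi y\rangle/m. \tag{2}$$
Indeed, $x$ and $y$ generate a finite-index subgroup of $G$, and $\varphi$ maps it into $\Lambda$. This restriction extends to an endomorphism of the real Heisenberg group. The extension has determinant $\delta$ on the plane and multiplies the centre by $\delta$, so its Jacobian is $\delta^2$.

### Adding squares to the degree

Call $u\in\Gamma$ *admissible* if every homomorphism $\Gamma\to F$ kills it. Twelfth powers are admissible. A *bracket form* is a formal sum $\omega=\sum_i\langle u_i,v_i\rangle$ with admissible entries. For $\varphi:\Gamma\to G$, put
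$$\omega(\varphi)=\sum_i\langle\varphi u_i,\varphi v_i\rangle\in\mathbb Z.$$
Integer coefficients are allowed, since we can repeat terms and interchange entries.

**Lemma 2.1.** *Given $M$ and bracket forms $\omega_1,\dots,\omega_s$, one can construct a link in $M$ with the following property. For any integers $r_1,\dots,r_s$, an explicit Dehn surgery on this link gives a manifold $M'$ with*
$$D(M',N)=\Big\{\deg\varphi+\kappa\sum_j r_j\,\omega_j(\varphi)^2\ :\ \varphi\in\operatorname{Hom}(\Gamma,G)\Big\}.$$

*Proof.* Choose disjoint embedded oriented surfaces $S_j\subset M$, each with one boundary component, whose standard pairs of generators represent the pairs $(u_i,v_i)$ of $\omega_j$. Thicken them to handlebodies $V_j=S_j\times[0,1]$. Let $\Sigma_j=\partial V_j$, and let $E$ be the exterior of these handlebodies.

The curve $C_j=\partial S_j\times\{\frac12\}$ separates $\Sigma_j$. Form $M'$ by regluing each $V_j$ by the $r_j$-th power $\tau_j$ of a Dehn twist along $C_j$. This is a Dehn surgery on $\bigcup C_j$.

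We first show that the same homomorphisms $\psi:\pi_1E\to G$ factor through $\pi_1M$ and through $\pi_1M'$. The twists act trivially on homology, so $H_1(M)$ and $H_1(M')$ are the same quotient of $H_1(E)$. Suppose $\psi$ factors through either fundamental group. Since $F$ is abelian, the composite $\pi_1E\to F$ factors through $H_1(M)$. Admissibility then gives $\psi(\pi_1\Sigma_j)\subset\Lambda$.

The curve $C_j$ is a product of commutators in $\pi_1\Sigma_j$, so $\psi(C_j)=z^{k_j}$ is central in $\Lambda$. Hence $\psi\circ\tau_{j*}=\psi$ on $\pi_1\Sigma_j$, and $\psi$ factors through both groups. If $\varphi$ is the resulting homomorphism on $\Gamma$, then $k_j=\pm\omega_j(\varphi)$.

It remains to compare degrees. We work near one surface and drop the index $j$. Let $f:M\to N$ induce $\varphi$, and lift $f|_\Sigma$ to $\hat N$. Write $t\cdot p$ for the action of $\mathbb R/\mathbb Z$ on $\hat N$. On an annulus around $C$, we may assume that
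$$f(\theta,s)=(k\theta)\cdot p,\qquad \tau(\theta,s)=(\theta+rh(s),s),$$
where $h$ increases from 0 to 1. Extend $h$ to $\Sigma$ by the constants 0 and 1. Then
$$H(w,t)=(trk\,h(w))\cdot f(w)$$
is a homotopy from $f|_\Sigma$ to $f\circ\tau$.

Inserting these homotopies between $f|_E$ and the maps $f|_{V_j}$ gives a map $M'\to N$ that induces $\psi$. We have $H^*\gamma=f^*\gamma+d(trkh)$. By (1), each insertion changes the degree by
$$\pm\kappa rk\int_\Sigma h\,f^*d\gamma=\pm\kappa rk^2.$$
Here $f^*d\gamma$ vanishes on the annulus, and its integral over the side $h=1$ is $\pm k$ by Stokes' theorem. The final sign depends only on the direction of the twist, which we choose to make it positive. ∎

### Making the source hyperbolic

Let $K\subset M$ be a null-homologous knot with exterior $E$, meridian $\mu$ and Seifert longitude $\lambda$. Let $M(k)$ be the filling along $\mu\lambda^k$, so that $M(0)=M$. We will use the following observation twice.

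$(*)$ *Let $X$ be a closed oriented aspherical 3-manifold. If all homomorphisms from $\pi_1M$ and from $\pi_1M(k)$ to $\pi_1X$ kill $\mu$ and $\lambda$, then $D(M(k),X)=D(M,X)$.*

Indeed, all the maps concerned can be made constant on the filling solid torus. Both sets are therefore the set of degrees of maps $(E,\partial E)\to(X,\text{point})$.

The next lemma uses the null-homotopic surgery of Boileau and Wang [BW].

**Lemma 2.2.** *Given $M$, one can construct a hyperbolic $M'$ with $D(M',N)=D(M,N)$.*

*Proof.* By Myers [My], $M$ contains a null-homotopic knot $K$ with hyperbolic complement. By hyperbolic Dehn surgery [Th], $M(k)$ is hyperbolic for some positive multiple $k$ of 12. Null-homotopies can be enumerated and hyperbolicity is decidable [Ku], so a search finds a null-homotopic knot and such a filling.

Let $\psi:\pi_1E\to G$ kill $\mu\lambda^k$, and let $U$ be the normal closure of $\psi(\mu)$ in the image of $\psi$. Since $K$ is null-homotopic, $\psi(\lambda)\in U$. As $\psi(\mu)=\psi(\lambda)^{-k}$, the group $U$ is generated by $k$-th powers of its own elements. Hence $U\subset\Lambda$. A nontrivial subgroup of $\Lambda$ maps onto $\mathbb Z$, so it cannot be generated by $k$-th powers. Thus $U=1$, and $(*)$ applies. ∎

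### Proof of Theorem A

We use the Davis–Putnam–Robinson–Matiyasevich theorem [Ma]: every recursively enumerable set of integers is Diophantine. As in [DLS, GL], commutators will encode multiplication.

By introducing unknowns, any Diophantine equation can be rewritten as a system $\mathcal E$ of equations
$$\sum_{i,j=0}^n c_{ij}\,\xi_i\xi_j=0,\qquad \xi_0=1, \tag{3}$$
with integer coefficients. For each unknown $\xi$, adjoin unknowns and quadratic equations that define $\xi^2,\dots,\xi^m$. A rational number $\xi$ with $m\xi^m\in\mathbb Z$ is an integer, because $2^m>m$. So we may assume that every solution of $\mathcal E$ in $\frac1m\mathbb Z$ is integral.

**Part 1.** Let $M_0$ be the connected sum of $d$ copies of $N$ and $2n$ copies of $S^1\times S^2$. Let $x^{(l)},y^{(l)}$ be the elements $x,y$ in the $l$-th copy of $G$. Let $g_i,h_i$, for $1\le i\le n$, be the free generators. Put
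$$a_0=x^{(1)},\quad b_0=y^{(1)},\quad a_i=g_i^{12},\quad b_i=h_i^{12}.$$
Consider the following bracket forms:

- (a) $\langle x^{(l)},y^{(l)}\rangle-\langle a_0,b_0\rangle$, for $2\le l\le d$;
- (b) $\langle a_0,a_i\rangle$, $\ \langle b_0,b_i\rangle$ and $\langle a_i,b_0\rangle-\langle a_0,b_i\rangle$, for $1\le i\le n$;
- (c) $\sum c_{ij}\langle a_i,b_j\rangle$, for each equation (3).

Apply Lemma 2.1 with all coefficients equal to an integer $R>d/\kappa$, and call the result $M_{\mathcal E}$. By (2), its degrees are exactly the numbers
$$\sum_{l=1}^d\delta_l^2+R\kappa\sum_\omega\omega(\varphi)^2,\qquad \delta_l=\langle\varphi x^{(l)},\varphi y^{(l)}\rangle/m, \tag{4}$$
where $\varphi$ ranges over $\operatorname{Hom}(\pi_1M_0,G)$. These numbers are nonnegative. We claim that $d$ occurs if and only if $\mathcal E$ has an integer solution.

Given a solution, let $\varphi$ be the identity on each copy of $G$, and set $\varphi(g_i)=x_0^{\xi_i}$ and $\varphi(h_i)=y_0^{\xi_i}$. All the forms vanish, and (4) equals $d$.

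Conversely, suppose that (4) equals $d$. Since $R\kappa>d$, all the forms vanish. By (a), the $\delta_l$ are equal, so $\delta_1=\pm1$. Hence $\langle\varphi a_0,\varphi b_0\rangle=\pm m$, and the vectors $X=\overline{\varphi a_0}$ and $Y=\overline{\varphi b_0}$ are independent. By (b), there are rational numbers $\xi_i$ with
$$\overline{\varphi a_i}=\xi_iX,\qquad \overline{\varphi b_i}=\xi_iY.$$
Therefore $\langle\varphi a_i,\varphi b_j\rangle=\delta_1m\,\xi_i\xi_j$. Taking $j=0$ gives $m\xi_i\in\mathbb Z$. By (c), $\xi$ solves $\mathcal E$, so it is integral.

This proves the claim. Part 1 now follows from Lemma 2.2.

**Part 2.** Take $d=1$. Fix $\mathcal E$ such that the set of values of $\xi_1$ on its integer solutions is non-recursive. For $\nu\in\mathbb Z$, the additional equation $\xi_1=\nu$ corresponds to the form $A-\nu B$, where $A=\langle a_1,b_0\rangle$ and $B=\langle a_0,b_0\rangle$. Now
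$$(A-\nu B)^2=(1-\nu)A^2+\nu(A-B)^2+(\nu^2-\nu)B^2.$$
Lemma 2.1 therefore realizes the degree sets (4), for all $\nu$, by surgeries $M_\nu$ on *one fixed link*. Simplicial volume does not increase under Dehn filling [Th, §6.5], so $\|M_\nu\|\le C$ for a constant $C$.

Simplicial volume is additive under connected sum [Gr]. Let $W$ be a connected sum of hyperbolic integral homology spheres with $\|W\|>C$.

Suppose that a map $M_\nu\#W\to N\#W$ has degree $k\neq0$. Pinching to $W$ gives $|k|\,\|W\|\le C+\|W\|$, so $|k|=1$. Pinching to $N$ gives $k\in D(M_\nu\#W,N)$. This set equals $D(M_\nu,N)$, because $\pi_1W$ is perfect and $G$ is solvable. Thus $M_\nu$ 1-dominates $N$.

Conversely, a degree-one map $M_\nu\to N$ is homotopic to a map that is a homeomorphism over a ball [Ep]. It therefore gives a degree-one map $M_\nu\#W\to N\#W$. So the set of $\nu$ for which $M_\nu\#W$ dominates $N\#W$ is non-recursive. ∎

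## 3. Prescribing the degree set

In Section 2, violating an equation merely increased the degree. We now use cup products to impose equations exactly. A homomorphism $\varphi:\Gamma\to\Lambda$ induces a map $\bar\varphi:H_1(M)\to\mathbb Z^2$.

**Lemma 3.1.** *Let $V$ be a finitely generated free abelian group, and let $\omega_1,\dots,\omega_s\in\bigwedge^2V$. One can construct $M_1$ with $H_1(M_1)=V\oplus\mathbb Z^s$ such that:*

1. *a homomorphism $h:V\to\mathbb Z^2$ is the restriction of some $\bar\varphi$ if and only if $(\bigwedge^2h)(\omega_k)=0$ for all $k$;*
2. *every map $M_1\to\hat N$ has degree zero.*

*Proof.* Consider pure braids with zero pairwise linking numbers. Their Milnor triple linking numbers add under stacking and are unchanged by taking the mirror image. Products of Borromean braids realize all possible values. These numbers are, up to a global sign, the coefficients of the triple cup product form of zero-surgery on the closure [Tu, CGO].

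Let $w_1,\dots,w_s$ be the basis of $\mathbb Z^s$. Choose such a braid $\sigma$ realizing $\sum_k\omega_k\wedge w_k$, and let $\sigma'$ be obtained by changing all its crossings. Let $M_1$ be zero-surgery on the closure of $\sigma\sigma'$. Its triple cup product form is $\pm2\sum_k\omega_k\wedge w_k$.

A pair $\alpha,\beta\in H^1(M_1;\mathbb Z)$ defines a map to $T^2$. This map lifts to $\hat N$ exactly when $e\,\alpha\smile\beta=0$. Since $H^2(M_1)$ is torsion-free, this means that $\alpha\smile\beta\smile\theta=0$ for every $\theta\in H^1(M_1)$. Taking $\theta$ dual to $w_k$ forces $\omega_k(\alpha,\beta)=0$. Conversely, these equations suffice when $\alpha$ and $\beta$ vanish on all the $w_k$. This proves the first assertion.

Represent $\alpha,\beta$ by closed forms. By (1), a lift has degree $\frac1e\int\eta\wedge d\eta$, where $d\eta=\pm e\,\alpha\wedge\beta$. The integral does not depend on the primitive $\eta$. Hence the degree depends only on $(\alpha,\beta)$, and it is the same for $(-\alpha,-\beta)$.

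Draw the closed braid around the origin of a plane, with $\sigma$ and $\sigma'$ opposite each other. We can make it invariant under $v\mapsto-v$ in $\mathbb R^3$. This symmetry preserves each oriented component and reverses the ambient orientation. It therefore extends to an orientation-reversing diffeomorphism of $M_1$ that acts by $-1$ on $H_1$. Precomposing with it replaces $(\alpha,\beta)$ by $(-\alpha,-\beta)$ and negates the degree. So the degree is zero. ∎

**Lemma 3.2.** *Given $M$, one can construct $M'$ with $D(M',N)=|F|\cdot D(M,\hat N)$.*

*Proof.* Put $b(M)=\sum_\chi\dim H^1(M;\mathbb C_\chi)$, summed over the nontrivial characters $\chi$ of $H_1(M)$ with $\chi^{12}=1$.

Suppose first that $b(M)=0$, and that $\varphi:\Gamma\to G$ has nontrivial image in $F$. Consider the resulting affine action on the plane. Its translation cocycle is a coboundary on the nontrivial part of the linear representation. The action therefore preserves a point or a line. So $\varphi(\Gamma)$ has infinite index, and $\deg\varphi=0$. Thus all maps of nonzero degree lift to $\hat N$, and we can take $M'=M$.

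It now suffices to decrease $b(M)$, when it is positive, without changing $D(M,\hat N)$. A nonzero class in $H^1(M;\mathbb C_\chi)$ defines an affine action of $\Gamma$ on $\mathbb C$ with linear part $\chi$ and no global fixed point. Choose $g$ with $\chi(g)\ne1$. As $g$ has a unique fixed point, the action is non-abelian. Some commutator $u$ therefore acts as a nontrivial translation, and so does $[g,u]$. Let $K$ be a knot representing $[g,u]$, and use the notation of $(*)$.

All the fillings $M(k)$ have the same first homology. Each character $\chi'$ in our sum is trivial on $\partial E$. By Poincaré duality with unitary coefficients, the image of
$$H^1(E;\mathbb C_{\chi'})\to H^1(\partial E;\mathbb C)$$
is a line. The group $H^1(M(k);\mathbb C_{\chi'})$ consists of the classes on $E$ that vanish on $\mu\lambda^k$. It thus has codimension one in $H^1(E;\mathbb C_{\chi'})$, except for at most one $k$, where it has codimension zero.

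For $\chi'=\chi$, the exceptional value is $k=0$, since our class vanishes on $\mu$ but not on $\lambda$. Hence $b(M(k))<b(M)$ for all but finitely many $k$. We find such a $k$ by computation.

Finally, let $\psi:\pi_1E\to\Lambda$ kill $\mu\lambda^k$, where $k$ is any integer. Since $\lambda$ is null-homologous in $E$, the element $\psi(\lambda)$ is central. Hence $\psi(\mu)$ is central too. By the choice of $K$, the longitude is a product of a double commutator and conjugates of $\mu^{\pm1}$. Their exponent sum is zero, because $\mu$ has infinite order in $H_1(E)$. Thus $\psi(\lambda)=1$, and then $\psi(\mu)=1$. By $(*)$, $D(M(k),\hat N)=D(M,\hat N)$. ∎

**Proof of Theorem B.** Let $V$ have basis $a_0,\dots,a_n,b_0,\dots,b_n$. For an integral quadratic form $Q=\sum c_{ij}\xi_i\xi_j$, put $\omega_Q=\sum c_{ij}\,a_i\wedge b_j$. Apply Lemma 3.1 to the elements
$$a_i\wedge a_j,\qquad a_i\wedge b_j-a_j\wedge b_i,\qquad \omega_{Q_1},\dots,\omega_{Q_r}.$$

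If $h:V\to\mathbb Z^2$ satisfies these conditions, then the integer matrix $p_{ij}=\det(ha_i,hb_j)$ is symmetric and has rank at most one. Hence
$$p_{ij}=t\,\xi_i\xi_j\quad\text{with}\quad t\in\mathbb Z,\ \ \xi\in\mathbb Z^{n+1},\ \ Q_1(\xi)=\dots=Q_r(\xi)=0.$$
Every such pair $(t,\xi)$ occurs: take $ha_i=(t\xi_i,0)$ and $hb_i=(0,\xi_i)$.

Now use Lemma 2.1 with target $\hat N$. For this target all elements are admissible, and $\kappa=1/e$. Each $\omega_Q$ gives a bracket form with value $etQ(\xi)$. The identity $2AB=(A+B)^2-A^2-B^2$ expresses $2P$ as an integer combination of squares of quadratic forms. Since all maps $M_1\to\hat N$ have degree zero, we obtain a manifold whose degrees onto $\hat N$ are exactly the numbers $2e\,t^2P(\xi)$. Lemmas 3.2 and 2.2 give the required $M$, with $c=2e|F|$.

For the first consequence, let $S$ be a recursively enumerable, non-recursive set of primes. Choose a system (3) whose integer solutions have exactly the elements of $S$ as their values of $\xi_1$. Take its left-hand sides as the $Q_i$, and let $P=\xi_0^3\xi_1$. For a prime $p$, the equation $t^2\xi_0^3\xi_1=p$ forces $t,\xi_0\in\{\pm1\}$. Replacing $\xi$ by $-\xi$ if necessary, we see that $cp\in D(M,N)$ if and only if $p\in S$.

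For the second consequence, take any system (3) and let $P=\xi_0^4$. Then $M$ dominates $N$ if and only if (3) has a rational solution. ∎

## 4. Equations in 3-manifold groups

We use the following extension of Makanin's theorem, due to Dahmani and Guirardel [DG].

> There is an algorithm that, given a presentation of a virtually free group and a finite system of equations with constants and rational constraints, decides whether the system has a solution.

Prescribing the image of an unknown in a finite quotient is a rational constraint.

Let $G$ be a finitely generated group with a finite list of finitely generated abelian subgroups $P_i$. A *system* consists of:

- finitely many equations with constants, in *ordinary* unknowns ranging over $G$ and *peripheral* unknowns, each ranging over a specified $P_i$;
- a homomorphism $q:G\to Q$ to a finite group, with prescribed values of $q$ on some of the ordinary unknowns.

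A subset of a finitely generated abelian group is *linear* if it is a finite union of cosets of subgroups. Linear sets are effectively closed under finite unions, intersections, products, and images and preimages under homomorphisms. Their emptiness is decidable.

Call $G$ *tractable relative to the $P_i$* if the projection of the solution set of any system to its peripheral unknowns is a linear set that can be computed from the system. This includes deciding solvability. The same then holds for finite disjunctions of systems, and with additional linear conditions on the peripheral unknowns.

Finitely generated abelian groups are tractable by linear algebra. Tractability is unchanged by conjugating the $P_i$. It passes to a finite-index subgroup $H$, relative to the groups $H\cap P_i$. Indeed, membership in a coset of a finite-index subgroup of $H$ is detected in a finite quotient of $G$.

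By adding unknowns and splitting into cases, we may assume that $q$ is prescribed on all ordinary unknowns, and that every equation is a *basic relation*:
$$xyz=1,\qquad x=c,\qquad\text{or}\qquad x=p.$$
Here $x,y,z$ are ordinary, $p$ is peripheral, and $c$ is the identity or a member of a fixed finite generating set.

### Two general lemmas

The reduction to a finite alphabet in the next proof follows Diekert and Lohrey [DL].

**Lemma 4.1.** *If $G_1,\dots,G_r$ are tractable, then so is $G=G_1*\dots*G_r$, relative to the union of their lists.*

*Proof.* Take generators from the factors, and consider a system of $\ell$ basic relations. A *pattern* consists of the following data.

- An alphabet $\mathcal A$ of at most $6\ell+4r|Q|$ letters, with an involution $a\mapsto a^{-1}$ that may have fixed points. Each letter is labelled by a factor and by an element of $Q$, compatibly with inversion.
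- For each relation $xyz=1$, either the empty word or a word $abc$ of three letters with the same factor label.
- For each relation $x=c$ or $x=p$, either the empty word or one letter labelled by the appropriate factor.

There are finitely many patterns. The group $\mathcal F(\mathcal A)=\langle\mathcal A\mid aa^{-1}=1\rangle$ is virtually free, and the labels define a homomorphism from it to $Q$. A pattern determines two problems, in which $w$ denotes the word assigned to a relation.

(i) Solve $xyz=uwu^{-1}$, with a new unknown $u$, or respectively $x=w$, in $\mathcal F(\mathcal A)$. Keep the prescribed images in $Q$.

(ii) Regard each letter as an unknown in its factor, with its label as its image in $Q$. Impose $aa^{-1}=1$ for each letter. Impose $w=1$, $w=c$ or $w=p$, according to the relation.

We can decide (i) by [DG]. Problem (ii) is a separate system in each factor, so its peripheral projection is a computable linear set. We claim that the projection for the original system is the union of these sets over the patterns for which (i) is solvable.

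A solution of (ii) defines a homomorphism $\mathcal F(\mathcal A)\to G$ compatible with the maps to $Q$. It carries a solution of (i) to a solution of the original system. This gives one inclusion.

Conversely, write a solution in $G$ in normal form, over the infinite alphabet $\bigsqcup_j(G_j\setminus\{1\})$. If $xyz=1$ in $G$, cancellation shows that the product of the three formal words is trivial or conjugate to $abc$, where $a,b,c$ lie in one factor and have product 1 there.

Call a letter *special* if it or its inverse occurs in one of these triples, or is the value of a constant or peripheral unknown in a relation. There are at most $6\ell$ special letters. Choose one letter from each remaining inverse pair. Classify the chosen letters by factor, by image in $Q$, and by whether they have order two. Replace each by a fixed representative of its class, and its inverse by the inverse representative.

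This substitution is a homomorphism of the groups of formal words. It fixes special letters and preserves images in $Q$. It therefore produces a pattern and solutions of (i) and (ii), with the original peripheral values. ∎

The next lemma is a version of the lifting principle of Rips and Sela [RS].

**Lemma 4.2.** *Let $\varepsilon:G_0\to G$ be an epimorphism. Suppose that $G_0$ is tractable relative to a list that includes subgroups $P_i^0$ mapped isomorphically onto the $P_i$. Fix lifts of the generators of $G$. Let $1\in R\subset\ker\varepsilon$, where membership in $R$ is expressible, using auxiliary unknowns, by a finite disjunction of systems with linear conditions.*

*Suppose there is an integer $C$ such that every solution of $\ell$ basic relations in $G$ has a lift to $G_0$, with peripheral values in the $P_i^0$, for which each relation holds up to a product of $C\ell$ elements of $R$. Then $G$ is tractable.*

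*Proof.* Insert $C\ell$ new unknowns, constrained to lie in $R$, into each relation. Replace $q$ by $q\varepsilon$. The solutions of the resulting problem in $G_0$ map onto the original solution set. ∎

### The geometric pieces

The area estimate below is in the spirit of [AL].

**Lemma 4.3.** *Let $O=\mathbb H^k/G$ be an orientable hyperbolic 3-manifold of finite volume, or a hyperbolic 2-orbifold of finite area whose singularities are cone points. Then $G$ is tractable relative to its cusp subgroups $P_i$.*

*Proof.* Fix $o\in\mathbb H^k$ with trivial stabilizer, and let $\zeta_i$ be the fixed point at infinity of $P_i$. Let $Y\subset O$ be the image of the rays $[o,\zeta_i)$ and of the segments $[o,co]$, for the generators $c$.

Choose a compact set $\Theta\subset O$ of codimension two that misses $Y$ and the cone points. For $k=2$, take a point. For $k=3$, split the compact core into a handlebody and a compression body, and take a generic spine of the handlebody.

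In both cases, the orbifold fundamental group $G_0$ of $O\setminus\Theta$ is a free product of the cusp groups and cyclic groups. Let $P_i^0$ be the cusp group joined to the base point along the $i$-th ray. By Lemma 4.1, $G_0$ is tractable relative to the $P_i^0$. Let $R$ consist of 1 and the conjugates of the finitely many meridians of $\Theta$ and their inverses.

Choose finitely many compactly supported vector fields, with supports missing $Y$ and the cone points, that span the tangent space at every point of $\Theta$. Composing their flows gives diffeomorphisms $h_s$, parametrized by a small closed ball $B\subset\mathbb R^m$. For every $\theta\in\Theta$, the map $s\mapsto h_s(\theta)$ is a submersion.

For a geodesic triangle $T\subset\mathbb H^k$, possibly with an ideal vertex, let $n_T(s)$ count the points of $T$ that lie over $h_s(\Theta)$. There is a constant $C_0$, independent of $T$, such that
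$$\int_B n_T(s)\,ds\le C_0\operatorname{area}(T). \tag{5}$$

To see this, let $\Theta'$ be an edge of $\Theta$, or $\Theta$ itself if $k=2$. The evaluation map $B\times\Theta'\to O$ is a submersion with compact domain, so it is a linear projection in finitely many charts. Its fibre product with $T$ is therefore $m$-dimensional, with volume at most a constant times $\operatorname{area}(T)$. The area formula for the projection of this fibre product to $B$ gives (5). By Sard's theorem, for almost every $s$ the intersections are transverse and avoid the sides of $T$. When $k=3$, they also avoid the vertices of $h_s(\Theta)$.

Now take a solution of $\ell$ basic relations. To $xyz=1$, associate the triangle $(o,xo,xyo)$. To $x=p$ with $p\in P_i$, associate $(o,po,\zeta_i)$. The total area is at most $\pi\ell$. By (5), some generic $s$ gives at most $C\ell$ intersections in total, where $C$ depends only on the fixed data.

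Lift each value $x$ to $G_0$ by applying $h_s^{-1}$ to the projection of $[o,xo]$. Generators receive fixed lifts, because $h_s$ fixes $Y$. Remove small discs around the intersection points from each triangle, and truncate ideal vertices deep in the cusps. The punctured triangles show that each relation holds up to a product of at most $C\ell$ elements of $R$. Lemma 4.2 applies. ∎

**Lemma 4.4.** *Let $X$ be a compact orientable Seifert manifold with hyperbolic base orbifold, or the orientable twisted $I$-bundle over the Klein bottle. Then $\pi_1X$ is tractable relative to its boundary subgroups.*

*Proof.* In the second case, use the fibration over the Möbius band. The orbifold group $B$ of the base is tractable relative to its boundary subgroups $\langle b_i\rangle$, either by Lemma 4.3 or because it is $\mathbb Z$. The group $\pi_1X$ is an extension of $B$ with kernel $\mathbb Z$, on which $B$ acts by its orientation character $w$.

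Suppose $\partial X\neq\emptyset$. Then $B$ is virtually free, so the extension class has finite order. Hence $\pi_1X$ embeds with finite index in $\mathbb Z\rtimes_wB$. Its boundary subgroups are its intersections with the groups $\mathbb Z\times\langle b_i\rangle$.

Every finite quotient of $\mathbb Z\rtimes_wB$ factors through some $(\mathbb Z/n)\rtimes_w\bar B$, with $\bar B$ a finite quotient of $B$ through which $w$ factors. Fix the images of all unknowns in this group. The system then separates into a system over $B$ and independent linear equations and congruences over $\mathbb Z$. So $\mathbb Z\rtimes_wB$ is tractable, and hence so is $\pi_1X$.

Suppose $X$ is closed. Let $B_0\to B$ be the epimorphism used in Lemma 4.3, obtained by removing a regular point of the base. Let $X_0$ be the exterior of the fibre over this point. Then
$$\pi_1X_0=\pi_1X\times_BB_0,$$
and this group is tractable by the previous case. The kernel of $\pi_1X_0\to\pi_1X$ maps isomorphically onto the kernel of $B_0\to B$, matching the conjugates of the meridians. Given a solution in $\pi_1X$, pair it with the lift to $B_0$ of its image in $B$. The resulting lift satisfies the hypothesis of Lemma 4.2. ∎

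### Gluing the pieces

**Lemma 4.5.** *If $N$ is irreducible and non-geometric, then $G=\pi_1N$ is tractable relative to the empty list.*

*Proof.* Write $N$ as the union of its JSJ pieces $N_v$ and collars $T_e\times[0,1]$ of the JSJ tori. By [WiZ, Lemma 2.4], the action on the Bass–Serre tree is 4-acylindrical. That is, no nontrivial element fixes a segment of five edges. Since $G$ is torsion-free, it acts freely on the set of unoriented five-edge segments.

Let $X_0\subset N$ consist of the pieces and one arc $\{\text{point}\}\times[0,1]$ in each collar. Its fundamental group $G_0$ is the free product of the groups $\pi_1N_v$ and a free group. By Lemmas 4.1, 4.3 and 4.4, it is tractable relative to the boundary groups of the pieces.

The kernel of $G_0\to G$ is normally generated by the edge relators $t_ea\,t_e^{-1}\iota_e(a)^{-1}$. Here $a$ ranges over a boundary group, $\iota_e$ is the gluing isomorphism, and $t_e$ is a fixed element. Let $R$ be the set of conjugates of these relators. It is closed under inversion. Membership in $R$ is expressed, for each $e$, by using two peripheral unknowns and the linear condition given by $\iota_e$.

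The preimage of $X_0$ in the universal cover of $N$ has a simply connected space over each vertex of the tree. Over each edge it has a family of parallel arcs. For every unoriented five-edge segment, choose one arc over its middle edge. Since the action on these segments is free, we can choose equivariantly.

Fix a base point $o$ in a vertex space. For $g\in G$, join $o$ to $go$ by a path that follows the geodesic in the tree. Over an edge with at least two further edges of this geodesic on each side, use the arc chosen for that five-edge segment. Over the other edges, use any arc. This defines a lift $\sigma(g)\in G_0$.

If $xyz=1$, then $\sigma(x)\sigma(y)\sigma(z)$ is represented upstairs by a loop over a tripod. The loop passes over each edge twice. The two passages use the same arc, except possibly over the two edges nearest to each end of each leg. There are at most 12 such edges.

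Replacing one arc by a parallel arc changes the loop by an element of $R$. After at most 12 replacements, the loop lies in a tree of simply connected spaces joined by single arcs, so it is trivial. Lemma 4.2 applies. ∎

**Proof of Theorem D.** By Lemma 4.1, we may assume that $N$ is prime. If $\pi_1N$ is virtually abelian, fix the cosets of the unknowns modulo a suitable finite-index normal abelian subgroup. The system then becomes linear. All other prime manifolds, apart from Nil and Sol, are covered by Lemmas 4.3–4.5. ∎

## 5. Decidable targets

We now prove Theorem C. Put $G=\pi_1N$. Degree zero always occurs, so we assume $d\ne0$.

The non-aspherical cases are classical. The set $D(M,S^1\times S^2)$ is $\mathbb Z$ if $b_1(M)>0$, and $\{0\}$ otherwise. If $G$ is finite, then $D(M,N)$ is the union of the residue classes $\varphi_*[M]\in H_3(G)=\mathbb Z/|G|$, over the finitely many homomorphisms $\varphi:\Gamma\to G$ [Ol]. From now on, $N$ is aspherical.

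**Lemma 5.1.** *Suppose that $N$ is neither Nil nor Sol. Given $M$ and $n\geq1$, one can compute the image of $D(M,N)$ in $\mathbb Z/n$.*

*Proof.* Fundamental groups of compact 3-manifolds are good in the sense of Serre. This follows from work of Agol, Wise, and Wilton–Zalesskii; see [AFW2]. In particular, every class in $H^3(G;\mathbb Z/n)$ comes from a finite quotient.

A search therefore finds a finite quotient $q:G\to Q$ and a class $\alpha\in H^3(Q;\mathbb Z/n)$ whose value on $q_*[N]$ is 1. For every $\varphi:\Gamma\to G$,
$$\deg\varphi\equiv\alpha\big((q\varphi)_*[M]\big)\pmod n.$$
List the homomorphisms $\Gamma\to Q$, and use Theorem D to decide which of them lift to $G$. Evaluate the right-hand side on those that do. ∎

### 5.1. Hyperbolic, $\widetilde{SL}_2$ and non-geometric targets

It suffices to compute from $M$ an integer $b$ with $D(M,N)\subset[-b,b]$. Lemma 5.1, with $n=2b+1$, then computes the whole set.

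If $N$ is hyperbolic or has a hyperbolic JSJ piece, then $\|N\|>0$ [Gr, So]. Degrees are then bounded by the number of tetrahedra of $M$ divided by $\|N\|$.

In the remaining cases, we use an effective form of the finiteness of Seifert volume [BG]. View $X=\widetilde{SL}_2(\mathbb R)$ as a principal $\mathbb R$-bundle over $\mathbb H^2$, with a connection form $\gamma$ whose curvature is the area form. Let $\mathcal G$ be the identity component of its isometry group. The fibre translations are central in $\mathcal G$. A representation $\rho:\Gamma\to\mathcal G$ has volume
$$\operatorname{vol}\rho=\int_Mf^*(\gamma\wedge d\gamma),$$
where $f:\tilde M\to X$ is any equivariant piecewise smooth map.

**Lemma 5.2.** *From $M$ one can compute an upper bound for $|\operatorname{vol}\rho|$ that is valid for all $\rho$.*

*Proof.* Choose points $\hat v\in X$ equivariantly for the vertices $v$ of $\tilde M$. Extend their projections to an equivariant straight map $\bar f:\tilde M\to\mathbb H^2$. Parallel transport of $\hat v$ along geodesics gives a section $s_v:\mathbb H^2\to X$. For an edge $vv'$, the curvature formula gives
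$$s_{v'}(x)-s_v(x)=\beta(vv')\pm\operatorname{area}(\bar fv,\bar fv',x),$$
where $\beta$ is a real 1-cochain on $M$. Summing around a triangle gives $\|\delta\beta\|_\infty\le\pi$.

We can add any real cocycle to $\beta$, by moving the $\hat v$ in their fibres and multiplying $\rho$ by a homomorphism to the fibre translations. This changes $f^*\gamma$ by a closed form, so it preserves the volume. We may therefore assume $\|\beta\|_\infty\le C$, where $C$ is computed from the coboundary matrix of $M$.

Using barycentric coordinates $t_v$ and affine combinations in the fibres, put $f=\sum_v t_v\,(s_v\circ\bar f)$. On a tetrahedron $T$ with vertex $v$, we have $f=s_v\circ\bar f+u$, where $|u|\le C+\pi$. All 3-forms on $\mathbb H^2$ vanish, so
$$\Big|\int_Tf^*(\gamma\wedge d\gamma)\Big|=\Big|\int_{\partial T}u\,\bar f^*(\text{area})\Big|\le4\pi(C+\pi).$$
Sum over the tetrahedra. ∎

Suppose that $N$ has $\widetilde{SL}_2$ geometry or is a non-geometric graph manifold. Then some finite cover $N'$, say with $k$ sheets, has a representation into $\mathcal G$ of volume $V\neq0$. This is immediate in the geometric case, and is the theorem of Derbez and Wang [DW] for graph manifolds.

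Pulling back $N'$ along $f:M\to N$ gives a $k$-sheeted cover of $M$, possibly disconnected. Its components carry representations of total volume $V\deg f$. Applying Lemma 5.2 to the finitely many $k$-sheeted covers of $M$ gives the required bound $b$.

### 5.2. Targets with geometry $\mathbb H^2\times\mathbb R$

Normalize the regular fibre $z$ to translate $\mathbb R$ by one. Let $w:G\to\{\pm1\}$ be the linear part of the action on $\mathbb R$.

Given $\varphi:\Gamma\to G$, choose an equivariant map $(f_1,f_2):\tilde M\to\mathbb H^2\times\mathbb R$ with $f_1$ straight. The signed areas of the triangles under $f_1$ form a 2-cocycle $A_\varphi$ twisted by $w\varphi$, with $\|A_\varphi\|_\infty\le\pi$. On $H^1(M;\mathbb R_{w\varphi})$, define
$$L_\varphi(c)=(A_\varphi\smile c)[M]\big/\operatorname{vol}N.$$
Then $\deg\varphi=L_\varphi([df_2])$.

For an integral twisted cocycle $c$ on $\Gamma$, the formula $\varphi_c(g)=z^{c(g)}\varphi(g)$ defines a homomorphism. Passing to $\varphi_c$ leaves $f_1$ unchanged and adds $[c]$ to $[df_2]$. Hence
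$$\deg\varphi_c=\deg\varphi+L_\varphi(c).$$

The values of $L_\varphi$ on integral classes therefore form a subgroup $m_\varphi\mathbb Z$ of $\mathbb Z$, with $m_\varphi\ge0$. The whole class $\deg\varphi+m_\varphi\mathbb Z$ lies in $D(M,N)$. If $m_\varphi=0$, then $L_\varphi=0$, and so $\deg\varphi=0$.

There are finitely many possible characters $w\varphi$. Compute cocycles generating the twisted integral $H^1$ for each of them. Since $\|A_\varphi\|_\infty\le\pi$, this gives a computable integer $b$ with $m_\varphi\le b$ for all $\varphi$.

Choose a multiple $n$ of $b!$ with $n>|d|$. If $\deg\varphi\equiv d\pmod n$, then $\deg\varphi\neq0$. So $m_\varphi$ is nonzero and divides $n$, which gives $d\in D(M,N)$. Thus Lemma 5.1 decides whether $d\in D(M,N)$. Finally, $M$ dominates $N$ exactly when one of $1,\dots,b$ lies in $D(M,N)$.

### 5.3. Flat targets

The following formula applies in both remaining cases. Suppose that $G$ acts freely, properly and cocompactly on $\mathbb R^3$ by volume-preserving affine maps. Given $\varphi$, send one lift of each vertex of $M$ to the origin. Extend equivariantly, and affinely on simplices. Then
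$$\deg\varphi=\frac{\text{sum of the signed volumes of the image tetrahedra}}{\operatorname{vol}(\mathbb R^3/G)}, \tag{6}$$
with one term for each tetrahedron of $M$.

Let $N$ be flat, and choose coordinates in which the action is rational. The holonomy is a cyclic rotation group or $(\mathbb Z/2)^2$, so it preserves a splitting $\mathbb Q^3=\mathbb Q\oplus\mathbb Q^2$.

Fix one of the finitely many homomorphisms from $\Gamma$ to the holonomy group. Its lifts to $G$, if any, form a computable lattice coset in the space of twisted cocycles $Z^1(\Gamma;\mathbb Q)\oplus Z^1(\Gamma;\mathbb Q^2)$. Formula (6) is linear in the first summand and quadratic in the second. A nonzero degree occurs exactly when this polynomial is nonzero. This decides domination.

For a prescribed degree, split the coset into finitely many cosets of a product lattice, and clear denominators. The condition $\deg\varphi=d$ becomes a finite disjunction of equations
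$$\sum_i(mt_i+r_i)\,q_i(w)=d'. \tag{7}$$
The unknowns $t,w$ are integer vectors. The integers $m,d'$ are nonzero, and the $q_i\in\mathbb Z[w]$ have degree at most two. We may assume that not all the $q_i$ vanish.

Suppose first that the $q_i$ have a nonconstant common factor $g\in\mathbb Z[w]$. For each factorization $d'=d_1d_2$, consider the pair of equations
$$g(w)=d_1,\qquad \sum_i(mt_i+r_i)(q_i/g)(w)=d_2.$$
One is linear, and the other has degree at most two. Solve the linear equation and substitute. Siegel's algorithm [Si] decides whether the remaining quadratic equation has an integer solution.

Suppose now that there is no such factor. We claim that (7) is solvable whenever it is solvable modulo every integer. Searching in parallel for a solution and for an obstructing modulus then decides it.

We use the following consequence of Ekedahl's sieve ([Ek]; see [PS, Lemmas 20 and 21]). Let the $q_i$ have no nonconstant common factor. Suppose that for each prime $p\nmid n$ there is a point modulo $p$ at which they do not all vanish. Then every residue class modulo $n$ contains a $w$ such that all primes dividing $\gcd_iq_i(w)$ divide $n$.

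Take $n=(md')^2$, and a solution $(t^0,w^0)$ of (7) modulo $n$. Solvability modulo the primes $p\nmid n$ supplies the hypothesis of the sieve. Choose $w\equiv w^0\pmod n$ as above, and put $h=\gcd_iq_i(w)$.

For a prime $p\mid n$, the congruence gives $v_p(h)\le v_p(d')$, because $v_p(n)>v_p(d')$. Hence $mh$ divides $n$. Moreover,
$$d'-\sum_i r_iq_i(w)\equiv m\sum_i t_i^0q_i(w)\pmod n.$$
So $mh$ divides the left-hand side. Thus (7) can be solved for $t$, which proves the claim.

### 5.4. Domination of Sol targets

Here $G$ has a normal subgroup $L\cong\mathbb Z^2$ whose quotient $\bar G$ is $\mathbb Z$ or $\mathbb Z/2*\mathbb Z/2$. The group $H^2(\bar G;L)$ is killed by 2, so $G$ embeds with finite index in $\frac12L\rtimes\bar G$.

Let $\bar G$ act on $\mathbb R$ in the standard way. We obtain a free, proper, cocompact, volume-preserving rational affine action of $G$ on $(L\otimes\mathbb R)\times\mathbb R$. Its quotient is homotopy equivalent to $N$, so (6) applies.

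Choose $\tau\in G$ in the subgroup $0\rtimes\bar G$ whose matrix $A$ on $L$ has eigenvalues $\lambda^{\pm1}$, with $\lambda>1$. Every element of $G$ is uniquely of the form $v\tau^jc$, where $v\in L$, $j\in\mathbb Z$, and $c$ lies in a fixed finite set.

Write the images of the generators of $\Gamma$ in this form, and fix the elements $c$. The relations in $\bar G$, if consistent, restrict the exponents $j$ to a computable affine lattice. We decide whether a nonzero degree occurs over this lattice, or over any given affine sublattice, by induction on its rank $k$.

Parametrize the lattice by $n\in\mathbb Z^k$. The remaining relations form a linear system
$$S(n)v=s(n),\qquad v\in\mathbb Z^r. \tag{8}$$
Its coefficients are rational polynomials in the entries of the matrices $X_i=A^{n_i}$. They are thus Laurent polynomials in the $\lambda^{n_i}$ over $\mathbb Q(\lambda)$.

The splitting of $\frac12L\rtimes\bar G$ gives a solution of (8) in $\frac12\mathbb Z^r$ for every $n$. Hence (8) has an integer solution exactly when it has a solution over the 2-adic integers $\mathbb Z_2$. By (6), the degree is, up to a fixed nonzero factor, a computable polynomial in $v$, $n$ and the $\lambda^{\pm n_i}$.

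The functions $n^\alpha\lambda^{\beta\cdot n}$ are linearly independent on every coset of a finite-index subgroup of $\mathbb Z^k$. In particular, we can compute the maximal rank of $S(n)$, and choose a minor $\Delta(n)$ of that size that is not identically zero. In rank zero, take $\Delta=1$.

Write $\Delta=\sum_\beta c_\beta\lambda^{\beta\cdot n}$. At a zero of $\Delta$, the two largest exponents $\beta\cdot n$ differ by at most a computable constant, since otherwise one term would dominate the sum. So the zeros lie in finitely many computable affine hyperplanes. These are handled by induction.

It remains to consider the parameters with $\Delta(n)\ne0$. Solve (8) by Cramer's rule and substitute into the degree. If the result is identically zero, these parameters give only degree zero. Otherwise there is a nonzero polynomial $R$ in $n$ and the $\lambda^{\pm n_i}$ such that, whenever $\Delta(n)R(n)\ne0$, the degree is not identically zero on the rational solution space of (8). Integer solutions, if there are any, are Zariski dense in that space.

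Let $\mathcal C$ be the closure of the group generated by $A$ in $SL_2(\mathbb Z_2)$. In the case just described, we claim that a nonzero degree with $\Delta\neq0$ occurs if and only if
$$\exists\,X\in\mathcal C^k\ \ \exists\,v\in\mathbb Z_2^r:\qquad \Delta(X)\ne0,\quad S(X)v=s(X). \tag{9}$$

Necessity is clear. For sufficiency, note that all larger minors of the augmented matrix $(S\mid s)$ vanish at integer parameters, and hence on $\mathcal C^k$. Cramer's rule then shows that the set of $X$ satisfying the condition in (9) is open. If nonempty, it contains $(A^{n_1},\dots,A^{n_k})$ for all $n$ in some coset of finite index. Choose $n$ in this coset with $R(n)\ne0$. Then (8) has integer solutions, and one of them has nonzero degree.

Finally, the centralizer of $A$ in $SL_2(\mathbb Z_2)$ is a compact one-dimensional 2-adic Lie group. Its infinite closed subgroup $\mathcal C$ is therefore open, and is defined in it by fixed congruences. So (9) is a first-order sentence about the valued field $\mathbb Q_2$. The theory of this field is decidable [AK]. This completes the proof of Theorem C. ∎

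## References

- [AFW1] M. Aschenbrenner, S. Friedl, H. Wilton, *Decision problems for 3-manifolds and their fundamental groups*, Geom. Topol. Monogr. 19 (2015).
- [AFW2] M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, EMS, 2015.
- [AK] J. Ax, S. Kochen, *Diophantine problems over local fields II*, Amer. J. Math. 87 (1965).
- [AL] I. Agol, Y. Liu, *Presentation length and Simon's conjecture*, J. Amer. Math. Soc. 25 (2012).
- [BG] R. Brooks, W. Goldman, *Volumes in Seifert space*, Duke Math. J. 51 (1984).
- [BW] M. Boileau, S. Wang, *Non-zero degree maps and surface bundles over $S^1$*, J. Differential Geom. 43 (1996).
- [CGO] T. Cochran, A. Gerges, K. Orr, *Dehn surgery equivalence relations on 3-manifolds*, Math. Proc. Cambridge Philos. Soc. 131 (2001).
- [CMV] C. Costoya, V. Muñoz, A. Viruel, *Finite sets containing zero are mapping degree sets*, Adv. Math. 457 (2024).
- [CMVV] C. Costoya, V. Muñoz, B. Valverde-Morales, A. Viruel, *Realizing additive monoids as mapping degree sets*, arXiv:2607.27993.
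- [Da] F. Dahmani, *Existential questions in (relatively) hyperbolic groups*, Israel J. Math. 173 (2009).
- [DG] F. Dahmani, V. Guirardel, *Foliations for solving equations in groups: free, virtually free, and hyperbolic groups*, J. Topol. 3 (2010).
- [DL] V. Diekert, M. Lohrey, *Word equations over graph products*, Internat. J. Algebra Comput. 18 (2008).
- [DLS] M. Duchin, H. Liang, M. Shapiro, *Equations in nilpotent groups*, Proc. Amer. Math. Soc. 143 (2015).
- [DSW] P. Derbez, H. Sun, S. Wang, *Finiteness of mapping degree sets for 3-manifolds*, arXiv:1010.1638.
- [DW] P. Derbez, S. Wang, *Graph manifolds have virtually positive Seifert volume*, J. London Math. Soc. 86 (2012).
- [Ek] T. Ekedahl, *An infinite version of the Chinese remainder theorem*, Comment. Math. Univ. St. Pauli 40 (1991).
- [Ep] D. Epstein, *The degree of a map*, Proc. London Math. Soc. 16 (1966).
- [GL] R. Gray, A. Levine, *Decidability of equations and first-order theory in Seifert 3-manifold groups*, arXiv:2512.07690.
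- [Gr] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).
- [HMZ] C. Hayat-Legrand, S. Matveev, H. Zieschang, *Computer calculation of the degree of maps into the Poincaré homology sphere*, Experiment. Math. 10 (2001).
- [HWZ] C. Hayat-Legrand, S. Wang, H. Zieschang, *Degree-one maps onto lens spaces*, Pacific J. Math. 176 (1996).
- [Ku] G. Kuperberg, *Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization*, Pacific J. Math. 301 (2019).
- [Lia] H. Liang, *Equation problem over central extensions of hyperbolic groups*, J. Topol. Anal. 6 (2014).
- [Liu] Y. Liu, *Finiteness of nonzero degree maps between three-manifolds*, J. Topol. 13 (2020).
- [LU] C. Löh, M. Uschold, *$L^2$-Betti numbers and computability of reals*, arXiv:2202.03159.
- [Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.
- [My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).
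- [OAI] OpenAI, *Hilbert's tenth problem over the rational numbers*, preprint, September 2026, github.com/openai/math.
- [Ol] P. Olum, *Mappings of manifolds and the notion of degree*, Ann. of Math. 58 (1953).
- [PS] B. Poonen, M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).
- [Ro] Y. Rong, *Degree one maps of Seifert manifolds and a note on Seifert volume*, Topology Appl. 64 (1995).
- [RS] E. Rips, Z. Sela, *Canonical representatives and equations in hyperbolic groups*, Invent. Math. 120 (1995).
- [Sc] P. Scott, *The geometries of 3-manifolds*, Bull. London Math. Soc. 15 (1983).
- [Si] C. L. Siegel, *Zur Theorie der quadratischen Formen*, Nachr. Akad. Wiss. Göttingen (1972).
- [So] T. Soma, *The Gromov invariant of links*, Invent. Math. 64 (1981).
- [Th] W. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes.
- [Tu] V. Turaev, *Milnor invariants and Massey products*, J. Soviet Math. 12 (1979).
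- [W] S. Wang, *Non-zero degree maps between 3-manifolds*, Proc. ICM 2002, Vol. II; arXiv:math/0304301.
- [WiZ] H. Wilton, P. Zalesskii, *Profinite properties of graph manifolds*, Geom. Dedicata 147 (2010).
- [WZ] S. Wang, Q. Zhou, *Any 3-manifold 1-dominates at most finitely many geometric 3-manifolds*, Math. Ann. 322 (2002).
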